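# Counting Constraint Satisfaction in Parallel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the counting constraint satisfaction problems inside polynomial time. Let $\mathcal F$ be a finite set of functions on a finite domain, with algebraic complex values. We show that $\#\mathrm{CSP}(\mathcal F)$ is either $\#\mathsf P$-hard or equivalent to solving linear systems over a finite set of prime fields. The reductions use logarithmic space and a constant number of rounds of queries. In the second case the problem lies in $\mathsf{NC}^2$, and it lies in logarithmic space if the set of fields is empty. The previous general upper bound, due to Cai and Chen, was polynomial time. The proof describes the supports of partial sums by morphisms, adapting the representation of cosets that Dahan introduced for Group Order Logic.

## I. Introduction

A counting constraint satisfaction problem asks for the sum, over all assignments to a set of variables, of a product of local weights taken from a fixed set $\mathcal F$. Examples include counting graph homomorphisms and evaluating partition functions of spin systems. Bulatov [5] proved that every unweighted problem of this kind is polynomial-time computable or $\#\mathsf P$-hard, and Dyer and Richerby [15] gave a second proof. Cai and Chen [10] extended the dichotomy to complex weights.

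These theorems leave the complexity of the tractable problems undetermined. In particular, they do not say whether those problems have fast parallel algorithms or whether some of them are $\mathsf P$-hard.

For decision problems, classification inside $\mathsf P$ is a long-standing programme. It was completed on the Boolean domain by Allender et al. [2], and Bodirsky and Moorhead [4] list the general case among the main open directions of the field. They place the conservative Mal'tsev problems in $\oplus\mathsf L$. Recently, Delic and Syed [13] placed all Mal'tsev decision problems in $\mathsf{NC}^2$.

The constraints of a tractable counting problem have Mal'tsev supports, so this last result decides in parallel whether the sum has a non-zero term. It does not evaluate the sum. With complex weights, it does not even decide whether the sum vanishes. The algorithm of [10] sums out one variable at a time, and each step creates cancellations that the next step must know about.

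In this article we settle the classification for counting. We prove that $\#\mathrm{CSP}(\mathcal F)$ is either $\#\mathsf P$-hard or equivalent to the solvability of linear systems over a finite set of prime fields (Corollary V.2). Every problem that is not $\#\mathsf P$-hard is therefore in $\mathsf{NC}^2$. The domain may have any finite size, and the weights may be any algebraic complex numbers.

Our starting point is Dahan's Group Order Logic [12]. The usual canonization algorithm refines a coset step by step, choosing a new representative each time, and a logic cannot make these choices. Dahan instead describes a coset as the preimage of a value under a morphism. Many such conditions can be imposed together, and the image of a morphism is obtained from generators of its domain.

A chain of dependent choices also obstructs a parallel algorithm, and the same change of representation removes it. We sum along a congruence in all variables at once. We show that the points where this sum survives cancellation are described by polynomially many morphisms with bounded images. These morphisms depend on many variables and are available only as subroutines. We prove that such descriptions can nevertheless be turned into generating sets in parallel. A constant number of summations then evaluates the instance.

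Several other ingredients have precedents.

- Bulatov's algorithm [5] also follows a chain of congruences and distinguishes its abelian and non-abelian steps.
- Our criterion is a variant of the Block Orthogonality condition of [10], where proportional rows are already central. We claim no novelty for the boundary of $\#\mathsf P$-hardness.
- Quadratic exponential sums are the main tractable case in [11]. Their link with $\oplus\mathsf L$ is known from stabilizer circuits [1].
- Layer-by-layer parallel algorithms for permutation groups appear in [19] and [3], and our handling of generators follows [6].

Section II defines the criterion. Section III derives its algebraic consequences and develops the representation by morphisms. Section IV proves the lower bounds, and Section V gives the algorithm.

## II. Orthogonal languages

We first fix the model of computation and recall the algebra that we need. We then define the condition that separates the two sides of the classification.

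### A. Preliminaries

We write $[b]=\{1,\dots,b\}$, and $[\![\varphi]\!]\in\{0,1\}$ for the truth value of $\varphi$. The *support* of a function is the set on which it is non-zero. We set $0^{-1}=0$.

A *language* $\mathcal F$ is a finite set of functions $D^r\to\overline{\mathbb Q}$, of various arities, on a finite set $D$. An instance of $\#\mathrm{CSP}(\mathcal F)$ is a list of members of $\mathcal F$ applied to tuples of variables among $x_1,\dots,x_n$. Their product is a function $W_0$ on $D^n$, and the task is to compute $Z=\sum_x W_0(x)$. Throughout, *bounded* means bounded independently of the instance.

An oracle algorithm is *shallow* if it runs for a bounded number of rounds, each consisting of a logspace computation followed by polynomially many simultaneous oracle calls. Replacing an oracle by a shallow subroutine preserves shallowness. A shallow algorithm without oracles runs in logarithmic space.

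Let $\mathrm{Lin}_p$ be the problem of deciding whether a linear system over $\mathbb F_p$ is solvable. It is complete for $\mathsf{Mod}_p\mathsf L$ and lies in $\mathsf{NC}^2$ [9], [20]. For a finite set $\mathcal P$ of primes, *$\mathcal P$-shallow* means shallow with the oracles $\mathrm{Lin}_p$, $p\in\mathcal P$. Every $\mathcal P$-shallow function is in $\mathsf{NC}^2$.

With the oracle $\mathrm{Lin}_p$, one can select the columns of a matrix that are not spanned by earlier columns. One can then find the unique solution supported on these columns by trying each value of each unknown. Solutions, kernels and intersections of subspaces are therefore computable by $\{p\}$-shallow algorithms.

Numbers lie in a fixed number field. They are written as integer polynomials in a primitive algebraic integer, divided by an integer, and fractions need not be reduced. Iterated sums, iterated products and division with remainder of integers and integer polynomials are in logarithmic space [18]. Hence so are iterated sums and products, inverses and equality tests in the field, as well as iterated products of polynomials over it. Undirected connectivity is also in logarithmic space [21].

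An algebra is *idempotent* if every operation satisfies $f(x,\dots,x)=x$. Its congruence classes are then subalgebras. A *Mal'tsev term* satisfies $m(x,y,y)=m(y,y,x)=x$. A *subuniverse* is a subalgebra or the empty set. We write $0$ for the equality congruence, and call a congruence *minimal* if it is minimal among the non-zero ones.

A *section* of an algebra is a quotient of a subalgebra. A finite algebra has finitely many sections. Subalgebras and quotients of sections are identified with sections in the natural way.

We use the following standard facts about finite algebras with a Mal'tsev term $m$ [16].

**(A1)** Congruences permute and form a modular lattice. A surjective morphism $h$ maps a congruence $\alpha$ to a congruence $h(\alpha)$, and maps each $\alpha$-class onto an $h(\alpha)$-class.

**(A2)** A congruence $\alpha$ is *abelian* if it satisfies the following equivalent conditions.

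- The map $m$ is a morphism on the algebra $\{(a,b,c): a\mathrel\alpha b\mathrel\alpha c\}$.
- The algebra of pairs $\alpha$ has a congruence $\Delta$ that relates $(a,a)$ to $(b,b)$ whenever $a\mathrel\alpha b$, and for which the diagonal is a union of classes.

Each $\alpha$-class, with any choice of zero, is then an abelian group in which $m(a,b,c)=a-b+c$.

**(A3)** Surjective morphisms map abelian congruences to abelian congruences.

**(A4)** Suppose that $B$ has a unique minimal congruence, and that it is not abelian. If $g:R\to B$ is surjective and $\alpha\wedge\beta\le\ker g$, then $\alpha\le\ker g$ or $\beta\le\ker g$.

The last two facts follow from the commutator rules $g([\alpha,\beta])=[g(\alpha),g(\beta)]$ and $[\alpha,\beta]\le\alpha\wedge\beta$.

Let $\alpha$ be minimal and abelian, and let the prime $p$ divide the size of some class. The pairs $(a,b)\in\alpha$ with $p(b-a)=0$ form a non-zero congruence, which must be $\alpha$. So all classes are vector spaces over $\mathbb F_p$. We call $p$ the *characteristic* of $\alpha$. We write $\mathcal P(\mathbf A)$ for the set of characteristics of minimal abelian congruences of sections of $\mathbf A$.

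### B. Derived functions

**Definition II.1.** Let $\langle\mathcal F\rangle$ be the least set of functions that contains $\mathcal F$ and $[\![x=y]\!]$ and is closed under the following operations.

1. Multiply members applied to arbitrary tuples of variables. Unused variables are allowed.
2. Sum over one variable.
3. Compose with a multiplicative map $\chi:\overline{\mathbb Q}\to\overline{\mathbb Q}$ such that $\chi(0)=0$ and $\chi(1)=1$.

The third operation provides complex conjugates, absolute values, inverses and indicators of supports.

**Lemma II.2.** *For every finite $\mathcal G\subseteq\langle\mathcal F\rangle$, there is a shallow reduction from $\#\mathrm{CSP}(\mathcal G)$ to $\#\mathrm{CSP}(\mathcal F)$.*

The proof is the usual interpolation argument [14], [10], and is given in Appendix A.

When the variables of a function $G$ are split into two tuples $u$ and $v$, we call $G(u,\cdot)$ the *row* of $u$.

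**Definition II.3.** The language $\mathcal F$ is *orthogonal* if, for every $G\in\langle\mathcal F\rangle$ and every split of its variables, any two rows are linearly dependent or orthogonal for the Hermitian inner product.

## III. First properties of orthogonal languages

We attach a Mal'tsev algebra to each orthogonal language and show that proportionality of rows defines congruences. We then explain how to compute with relations described by morphisms.

### A. Polymorphisms, sections, rows

Let $\mathcal F$ be orthogonal. Let $\mathcal W$ consist of the members of $\langle\mathcal F\rangle$ with elements of $D$ substituted for some of their variables, possibly none. This set is closed under the operations of Definition II.1. Its members still have dependent or orthogonal rows, since a substituted variable can be regarded as part of the row index.

Let $\Gamma$ be the set of relations whose indicators lie in $\mathcal W$. It contains equality, all singletons and all supports of members of $\mathcal W$. It is closed under conjunction. It is also closed under projection, because a projection is the support of a sum of indicators.

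Let $\mathbf D$ be the algebra on $D$ whose operations are all those preserving $\Gamma$. It is idempotent. By the Galois correspondence between operations and relations [17], every subalgebra of a finite power of $\mathbf D$ belongs to $\Gamma$.

The next lemma follows the argument used in the unweighted case [7], [15].

**Lemma III.1.** *The algebra $\mathbf D$ has a Mal'tsev term.*

*Proof.* Regard binary operations as tuples indexed by $D^2$. As $g$ ranges over the ternary operations of $\mathbf D$, the pairs $(g(x,x,y),g(x,y,y))$ form a subalgebra of a power of $\mathbf D$. The three projections give the pairs $(x,x)$, $(x,y)$ and $(y,y)$.

In the indicator of this relation, the rows of $x$ and $y$ are not orthogonal. Being dependent $0/1$ vectors, they are equal. So the relation contains $(y,x)$, and the corresponding $g$ is a Mal'tsev operation. ∎

Let $A_i=D_i/\theta_i$ be sections of $\mathbf D$. A function on $\prod_iA_i$ is *available* if its pullback to $\prod_iD_i$, extended by zero to $D^n$, lies in $\mathcal W$. Indicators of subalgebras are available, and supports of available functions are subuniverses.

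**Lemma III.2.** *Available functions are closed under the operations of Definition II.1, with variables ranging over sections. If $G(u,v)$ is available and non-zero, then the indices of its non-zero rows form a subalgebra, on which proportionality of rows is a congruence. The number of classes is at most the number of columns.*

*Proof.* The function $s_i(d)=\sum_{d'}[\![d\mathrel{\theta_i}d']\!]$ lies in $\mathcal W$. Summing over $A_i$ amounts to multiplying the pullback by $s_i^{-1}$ and summing over $D$. The other closure properties are immediate.

Multiply the pullback of $G$ by $|s_i|^{-1/2}$ for each column variable. The resulting rows have the same inner products as those of $G$. Hence the rows of $G$ are pairwise dependent or orthogonal, which bounds the number of classes. It also shows that
$$\sum_v G(u,v)\,\overline{G(u',v)}$$
is non-zero exactly when the two rows are non-zero and proportional. This function is available, so its support is a subalgebra. ∎

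The algebra $\mathbf D$ has infinitely many operations. For computations we keep finitely many: the Mal'tsev operation and, for each non-invariant relation of arity at most four, one operation violating it. This reduct has the same sections as $\mathbf D$, with the same congruences. By (A2), it also has the same abelian congruences, and thus the same set $\mathcal P(\mathbf D)$.

### B. Morphism-definable relations

For the rest of this section, $\mathbf A$ is a finite idempotent algebra with finitely many operations and a Mal'tsev term $m$. The following definition adapts the morphism-definable subgroups of [12].

**Definition III.3.** A *test* of width $b$ on an algebra $R$ is a pair $(h,C)$ such that:

- $h:R\to[b]$ is a map whose kernel is a congruence;
- $C\subseteq[b]$, and $h^{-1}(C)$ is a subuniverse.

An element $x$ *passes* the test if $h(x)\in C$. We regard $h$ as a morphism onto the algebra $h(R)\cong R/\ker h$.

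A *presentation* of depth $\ell$ and width $b$ consists of sections $A_1,\dots,A_n$ of $\mathbf A$ and $\ell$ lists of tests of width $b$. Put $R_0=\prod_iA_i$. The $t$-th list consists of tests on $R_{t-1}$, and $R_t$ is the set of elements passing all of them. The *presented relation* is $R_\ell$.

An algorithm receives the sections and the sets $C$ explicitly, and evaluates the maps $h$ through an oracle. A map in the $t$-th list may depend on every coordinate, and may be evaluated only on $R_{t-1}$.

**Theorem III.4.** *For fixed $\mathbf A$, $\ell$ and $b$, a $\mathcal P(\mathbf A)$-shallow algorithm with this oracle computes a generating set of the presented relation, or reports that the relation is empty.*

An ordinary constraint is a test whose morphism projects onto the scope of the constraint. The theorem therefore contains the known $\mathsf{NC}^2$ bound for Mal'tsev decision problems [13]. For counting, we need arbitrary morphisms and depth greater than one.

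We begin with two ways of using generators.

**Lemma III.5.** *Given generators of $R$ and an oracle for a morphism $h$ on $R$ with a bounded number of values, a shallow algorithm computes $h(R)$, its operation tables and a preimage of each element.*

*Proof.* Keep one generator for each value taken on the generators. Apply every operation to the elements kept, and keep one result for each new value. This process stabilizes after at most $|h(R)|$ repetitions. ∎

For a subalgebra $R\le T\times B^V$ and $y\in T$, let $R_y$ be the *fibre* of $R$ over $y$, that is, the set of elements with first component $y$. By idempotence it is a subuniverse. Index sets such as $V$ are always ordered.

**Lemma III.6.** *Let $B$ be a section, and let $R\le T\times B^V$ project onto $T$. Given generators of $T$ and an oracle returning generators of any fibre, a shallow algorithm computes generators of $R$.*

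*Proof.* Lift the generators of $T$ to $R$. The lifts generate a subalgebra $Q_0$ that meets every fibre. For every $i\in V$ and every value $a$ taken by $Q_0$ at $i$, use Lemma III.5 to find $s\in Q_0$ with $s_i=a$. Add generators of the fibre containing $s$. Let $Q$ be the subalgebra generated by all these elements.

Take $z\in R$ and $i\in V$. Choose $z'\in Q_0$ in the fibre of $z$, and let $s$ be the element found for the value $z'_i$. Then $m(s,z',z)$ lies in the fibre of $s$ and has value $z_i$ at $i$. So every value that $R$ takes at $i$ is taken in some fibre contained in $Q$.

Now suppose that $z'\in Q$ lies in the fibre of $z$ and agrees with $z$ before $i$. Choose $s$ with $s_i=z'_i$ whose fibre is contained in $Q$. The element $t=m(z,z',s)$ lies in that fibre. It agrees with $s$ before $i$, and $t_i=z_i$. Hence $m(t,s,z')\in Q$ lies in the fibre of $z$ and agrees with $z$ up to and including $i$. Induction on $i$ gives $z\in Q$. ∎

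### C. Computing generators

We now prove Theorem III.4. List the sections of $\mathbf A$ by non-decreasing size. We argue, for all $\ell$ and $b$ at once, by induction on the last section $B$ of this list that is allowed among the $A_i$.

If $|B|=1$, then $R_0$ is a single tuple, and we evaluate the tests on it one list at a time.

If $B$ has distinct minimal congruences $\theta$ and $\theta'$, it embeds in $B/\theta\times B/\theta'$. Replace each coordinate over $B$ by two coordinates over these quotients. Add a first list of tests requiring each such pair to lie in the image of $B$. The induction hypothesis then applies.

We may therefore assume that $B$ has a unique minimal congruence $\mu$. A *model* of $R_t$ consists of the following data.

- A presentation of an algebra $T$, of bounded depth and width, that uses only sections before $B$.
- A set $V$ and, for each $i\in V$, a coordinate map $\tau_i:T\to B/\mu$.
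- A subalgebra $R$ of
$$T*V=\{(y,x)\in T\times B^V: x_i\in\tau_i(y)\text{ for all }i\in V\}$$
that projects onto $T$, with a subroutine returning generators of its fibres.
- A subroutine computing an isomorphism $R\to R_t$.

All subroutines, including those evaluating the tests of $T$, must be $\mathcal P(\mathbf A)$-shallow relative to the original oracle.

Replacing each factor $B$ of $R_0$ by $B/\mu$ gives a model of $R_0$ with $R=T*V$. From any model, the induction hypothesis gives generators of $T$, and Lemma III.6 gives generators of $R$. It thus suffices to turn a model of $R_{t-1}$ into a model of $R_t$.

We view the $t$-th list as a list of tests $(h_e,C_e)$ on $R$, and write $\kappa$ for the congruence of $R$ whose classes are the fibres. Whenever a necessary condition turns out to be unsatisfiable, we stop and report emptiness.

**Case 1: $\mu$ is abelian, of characteristic $p$.**

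The fibres are affine spaces over $\mathbb F_p$. In this case our fibre subroutine always returns a point and a basis of the direction space. Since $h_e$ preserves $m$, its restriction to a fibre is an affine map onto an affine space of bounded size. Evaluating it on an affine basis gives its matrix.

Compute the algebras $h_e(R)$ by Lemma III.5, and discard the tests passed by all of $R$. For each remaining $e$, choose a maximal proper subalgebra of $h_e(R)$ containing $C_e\cap h_e(R)$. Let $M_e$ be its preimage, and choose $z_e\in R\setminus M_e$.

We shall replace $R$ by $\bigcap_eM_e$. This loses no element that passes all tests, and it strictly shrinks every remaining image $h_e(R)$. After at most $b$ such passes, we have a model of $R_t$.

Maximality and (A1) give the following property.

> $(*)$ For every congruence $\nu$ of $R$, the union of the $\nu$-classes meeting $M_e$ is either $M_e$ or $R$.

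Indeed, this union is the preimage of the union of the $h_e(\nu)$-classes meeting $h_e(M_e)$, and the latter is a subalgebra containing $h_e(M_e)$.

Call $e$ *transversal* if $M_e$ meets every fibre. By $(*)$, this holds exactly when $M_e$ meets the fibre of $z_e$. Otherwise $M_e$ is a union of fibres.

For transversal $e$, let $L_e(y)$ be the direction of the affine space $M_e\cap R_y$. Consider the relation
$$\lambda_e=\{(z,z')\in\kappa:\ \exists c\in M_e,\ c\mathrel\kappa z\text{ and }m(c,z,z')\in M_e\}.$$
It is a subalgebra of $R^2$, because $m$ is a morphism on $\kappa$-related triples. On the fibre $R_y$, it is equality modulo $L_e(y)$. Hence it is a congruence.

Let $\nu_e$ be the meet of $\kappa$ and of all $\lambda_f$ with $f<e$ transversal. *Select* a transversal $e$ if the $\nu_e$-class of $z_e$ meets $M_e$. This is a linear system in one fibre. It does not depend on which earlier indices were selected, so all selections are made simultaneously.

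Let $R'$ be the intersection of $R$ with the selected $M_e$. We make two observations.

First, $R'$ meets every fibre. By $(*)$, a selected $M_e$ meets every $\nu_e$-class. Going through the selected indices in order, we can therefore move any point into $M_e$ within its $\nu_e$-class. This move preserves the fibre and membership in every earlier selected $M_f$.

Second, every $M_e$ contains or avoids each fibre of $R'$. This is clear unless $e$ is transversal and unselected. In that case, $(*)$ shows that $M_e$ is a union of $\nu_e$-classes. So $L_e(y)$ contains the intersection of the earlier $L_f(y)$, taken inside the direction of $R_y$. By induction on $e$, it contains the direction of $R'_y$.

The fibres $R'_y$ are computable by linear algebra. By (A1), the sets $h_e(R'_y)$ are the classes of a congruence of $h_e(R')$. Hence the map
$$\bar h_e(y)=\min h_e(R'_y)$$
has a congruence of $T$ as its kernel, and Lemma III.5 evaluates it. By the second observation, $\bar h_e(y)\in h_e(M_e)$ holds exactly on the projection of $R'\cap M_e$ to $T$.

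Thus $(\bar h_e,h_e(M_e))$ is a test on $T$. Append these tests to the presentation as one list, and keep the fibres $R'_y$. This gives a model of $\bigcap_eM_e$, as required.

**Case 2: $\mu$ is not abelian.**

Here we maintain $R=T*V$. To *move $i$ into $T$* means to remove $i$ from $V$, make $x_i$ a coordinate of the presentation over a proper subalgebra of $B$, and add the test $x_i\in\tau_i(y)$. Earlier tests ignore the new coordinate.

If $\tau_i(T)\neq B/\mu$, the classes in $\tau_i(T)$ make up a proper subalgebra of $B$. Move all such $i$ into $T$. This does not change $R$, which now projects onto $B$ at every $i\in V$.

*Step 1: each test involves boundedly many coordinates in $V$.* Fix a test $(h,C)$ and put $\eta=\ker h$. Let $\eta_i$ be the kernel of the projection to $x_i$. Let $\alpha_i$ be the congruence of agreeing everywhere except possibly at $x_i$.

We have $\alpha_i\wedge\eta_i=0$, and $\alpha_i$ projects onto $\mu$. By modularity, $\alpha_i$ is minimal. Moreover $\alpha_i\le\eta_j$ exactly when $j\ne i$, so the $\eta_i$ are distinct. The set
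$$U=\{i\in V:\eta\le\eta_i\}$$
therefore has at most $b^b$ elements. It is found by applying Lemma III.5 to the morphisms $(h,x_i)$.

For $i\notin U$, (A4) gives $\eta\wedge\alpha_i\ne0$, so $\alpha_i\le\eta$. Put $\gamma=\bigwedge_{i\in U}\eta_i$, which contains $\eta$. Since fibres are full products, modularity gives
$$\gamma\wedge(\eta\vee\kappa)=\eta\vee(\gamma\wedge\kappa)=\eta\vee\bigvee_{i\notin U}\alpha_i=\eta.$$

Let $\bar h(y)$ be the set $h(R_y)$. By (A1), this is a morphism on $T$, and its pullback to $R$ has kernel $\eta\vee\kappa$. We evaluate it by varying only the coordinates in $U$.

The displayed equation says that $(\bar h(y),x_U)$ determines $h(y,x)$. The test therefore has the form
$$(\bar h(y),x_U)\in C',\qquad C'\le\bar h(T)\times B^U,$$
and Lemma III.5 computes $C'$.

*Step 2: decomposing $C'$.* Let $U'\subseteq U$ consist of the coordinates at which $C'$ projects onto $B$. We claim that a tuple $w$ lies in $C'$ if and only if both of the following hold.

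- **(a)** Some member of $C'$ agrees with $w$ outside $U'$, and agrees with it modulo $\mu$ on $U'$.
- **(b)** The tuple $w$ satisfies every equation $w_i=g(w_j)$ valid on $C'$, where $i\in U'$, $j$ is another coordinate, and $g$ is a morphism from the $j$-th projection of $C'$ onto $B$.

Necessity is clear. For sufficiency, take a witness $w'$ for (a) that also agrees exactly with $w$ on the coordinates of $U'$ before $i$. Let $\delta$ be the congruence of $C'$ defined by this kind of agreement. Its image at coordinate $i$ is $\mu$ or $0$.

If the image is $\mu$, then (A1) lets us change $w'$ within its $\delta$-class so that $w'_i=w_i$.

If the image is $0$, then by (A4) one of the kernels whose meet is $\delta$ already determines coordinate $i$. For reasons of size, it is not the kernel of a map to $B/\mu$. So it belongs to a coordinate $j$ with $w_j=w'_j$, and (b) gives $w_i=w'_i$. Induction on $i$ proves the claim.

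Condition (a) involves only $\bar h(y)$, the values $\tau_i(y)$ for $i\in U'$, and the $x_j$ for $j\in U\setminus U'$. It confines each of these $x_j$ to a proper subalgebra of $B$. Again for reasons of size, an equation in (b) has one of two forms: $x_i=g(x_j)$ with $g$ an automorphism of $B$, or $x_i=g(\bar h(y))$.

*Step 3: elimination.* Collect these conditions over all tests. The equations $x_i=g(x_j)$ define a graph on $V$.

Let $K$ be a connected component, with least vertex $r$. Let $B_K$ be the subuniverse of values of $x_r$ that extend to an assignment of $K$ satisfying these equations and the confinements from (a). The extension is unique. It has the form $x_i=g_i(x_r)$, with each $g_i$ an injective morphism on $B_K$. We compute these data by connectivity in the graph on $V\times B$ that joins $(j,a)$ to $(i,g(a))$ for each equation.

If $B_K\ne B$, move every $i\in K$ into $T$, over the subalgebra $g_i(B_K)$.

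If $B_K=B$, no variable of $K$ is confined, so none occurs directly in a condition (a). Substitute $g_i(x_r)$ for each $x_i$. There are then two possibilities.

- Some equation $x_i=g(\bar h(y))$ has $i\in K$. Use one such equation to eliminate $x_r$ too, retaining the condition that $\bar h(y)$ lies in the domain of $g$.
- There is no such equation. Keep $r$ in $V$. Since automorphisms preserve $\mu$, the conditions $x_i\in\tau_i(y)$ for $i\ne r$ become $g_i(\tau_r(y))=\tau_i(y)$.

A variable $x_r$ that stays in $V$ is now subject only to $x_r\in\tau_r(y)$. Every other condition requires boundedly many morphism values and new coordinates to lie in a subuniverse. It is therefore a test of bounded width. Appending these tests gives a model of $R_t$, whose isomorphism is computed by undoing the substitutions.

Each case adds boundedly many lists and boundedly many levels of subroutine calls, and $\ell$ is fixed. The algorithm is therefore $\mathcal P(\mathbf A)$-shallow. This proves Theorem III.4. ∎

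## IV. Lower bounds

Both lower bounds use standard reductions. The first relies on the following consequence of the theorem of Bulatov and Grohe [8]. Let $H$ be a symmetric matrix with non-negative real algebraic entries. If $H$ has a non-singular $2\times2$ submatrix with positive entries, then computing $\sum_\xi\prod_{uv\in E}H(\xi(u),\xi(v))$ on an input graph with edge set $E$ is $\#\mathsf P$-hard under polynomial-time Turing reductions. Here $\xi$ ranges over the maps from the vertices to the indices of $H$.

**Theorem IV.1.** *If $\mathcal F$ is not orthogonal, then $\#\mathrm{CSP}(\mathcal F)$ is $\#\mathsf P$-hard.*

*Proof.* Suppose that two rows of $G\in\langle\mathcal F\rangle$ are neither dependent nor orthogonal. The function
$$H(u,u')=\Big|\sum_vG(u,v)\,\overline{G(u',v)}\Big|$$
is symmetric and lies in $\langle\mathcal F\rangle$. Its principal submatrix on the two given indices has positive entries. By the strict Cauchy–Schwarz inequality, this submatrix is non-singular.

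Representing each vertex by a tuple of variables reduces the partition function of $H$ to $\#\mathrm{CSP}(\{H\})$. Lemma II.2 completes the reduction. ∎

**Theorem IV.2.** *If $\mathcal F$ is orthogonal and $p\in\mathcal P(\mathbf D)$, then $\mathrm{Lin}_p$ has a shallow reduction to $\#\mathrm{CSP}(\mathcal F)$.*

*Proof.* Take a class $X$ with at least two elements of a minimal abelian congruence of characteristic $p$. Choose a zero and an element $e\ne0$ in $X$. By idempotence and (A2), the relations $x+y=z$ and $x=e$ on $X$ are subalgebras. Their pullbacks to $D$ lie in $\Gamma$.

Any linear system over $\mathbb F_p$ can be rewritten in logarithmic space using only equations $x+y=z$ and $x=1$. It is solvable over $\mathbb F_p$ exactly when it is solvable over $X$ with $e$ in place of $1$. One direction uses the map $c\mapsto ce$, and the other uses a linear form sending $e$ to $1$.

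It remains to count the solutions of an instance over a fixed finite set $\Gamma_0$ of relations with indicators in $\langle\mathcal F\rangle$, in which some arguments are constants. We remove the constants as in [7]. Introduce a variable $z_d$ for each $d\in D$, and replace the constant $d$ by $z_d$. Add the constraints saying that $d\mapsto z_d$ preserves each relation of $\Gamma_0$.

By inclusion–exclusion over the equalities $z_d=z_{d'}$, boundedly many queries give the number of solutions in which this map is injective. An injective endomorphism of a finite structure is an automorphism. So this number is $|\mathrm{Aut}(D,\Gamma_0)|$ times the desired count. We conclude by Lemma II.2. ∎

## V. Counting by linear algebra

We now show that the linear systems of Theorem IV.2 account for the whole complexity of an orthogonal language.

**Theorem V.1.** *If $\mathcal F$ is orthogonal, then $\#\mathrm{CSP}(\mathcal F)$ has a $\mathcal P(\mathbf D)$-shallow algorithm.*

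Together with Section IV, this gives the classification.

**Corollary V.2.** *For every language $\mathcal F$ on a finite domain $D$, one of the following holds.*

1. *$\#\mathrm{CSP}(\mathcal F)$ is $\#\mathsf P$-hard.*
2. *For some set $\mathcal P$ of primes at most $|D|$, the problem $\#\mathrm{CSP}(\mathcal F)$ is equivalent under shallow reductions to the family $(\mathrm{Lin}_p)_{p\in\mathcal P}$. In particular, it lies in $\mathsf{NC}^2$, and it is computable in logarithmic space if $\mathcal P=\emptyset$.*

The rest of this section proves Theorem V.1. We work in a number field containing the values of $\mathcal F$ and the $p$-th roots of unity for all $p\in\mathcal P(\mathbf D)$. The word *computable* now means computable by a $\mathcal P(\mathbf D)$-shallow algorithm.

### A. Summing along a congruence

A *state* consists of:

- sections $A_i=D_i/\theta_i$ of $\mathbf D$, for $i\in[n]$;
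- a subroutine computing an available function $W$ on $\prod_iA_i$ with $\sum W=Z$;
- a presentation of bounded depth and width, with computable tests, of a relation $S\subseteq\prod_iD_i$ whose image in $\prod_iA_i$ is the support $R$ of $W$.

Initially $A_i=\mathbf D$ and $W=W_0$, and $S$ is presented by the supports of the constraints.

In any state, we can find an element of $R$ whose coordinates lie in prescribed subuniverses, or learn that none exists. To do so, append the pullbacks of these conditions as a list of tests and apply Theorem III.4 to the reduct chosen in Section III-A. We call this a *search*. Singletons and congruence classes are permitted in a search.

> **Algorithm 1: evaluation of $Z$**
>
> For each section $B$ of $\mathbf D$ with $|B|>1$, in order of non-increasing size:
>
> 1. If $R$ is empty, return $0$. Otherwise replace each $A_i$ by the $i$-th projection of $R$.
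> 2. Choose a minimal congruence $\mu$ of $B$, and put $V=\{i:A_i=B\}$.
> 3. Let $\pi$ reduce all coordinates in $V$ modulo $\mu$, and put $W'(y)=\sum_{\pi(x)=y}W(x)$.
> 4. Replace the current state by a state for $W'$.
>
> Return the value of $W$ at the only remaining tuple.

The iteration for $B$ removes every occurrence of $B$ and creates only smaller sections. So all sections have one element at the end, and the number of iterations is bounded. Step 1 is performed by searches. The function $W'$ is available by Lemma III.2, and $\sum W'=Z$.

Step 4 thus requires two things: a subroutine for $W'$, and tests describing its support.

Let $\kappa$ be the kernel of $\pi$ on $R$. We again call its classes *fibres*. After Step 1, $R$ projects onto $B$ at every $i\in V$.

**Lemma V.3.** *For every congruence $\rho\le\kappa$ of $R$, there is a set $I\subseteq V$ such that, for all $x\in R$, projection to $I$ is a bijection from the class $x/\rho$ to $\prod_{i\in I}(x_i/\mu)$.*

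*Proof.* Let $\rho_i$ consist of the pairs in $\rho$ that agree before $i$. Its image at coordinate $i$ is a congruence contained in $\mu$, so it is $0$ or $\mu$. Put $i$ in $I$ when it is $\mu$.

The first coordinate at which two $\rho$-related tuples differ belongs to $I$. This gives injectivity. For $i\in I$, (A1) shows that each $\rho_i$-class takes all values of a $\mu$-class at $i$. Adjusting the coordinates of $I$ in order gives surjectivity. ∎

We call the members of $I$ the *pivots* of $\rho$. For a pivot $i$, let $\alpha_i$ consist of the pairs in $\rho$ that agree on all other pivots. It projects onto $\mu$ at coordinate $i$, and meets the kernel of this projection in $0$. By modularity, it is minimal. Define
$$G_i(x,a)=\sum_{x'}[\![x\mathrel{\alpha_i}x']\!]\,[\![x'_i=a]\!]\,W(x'),\qquad \sigma_i(x)=\sum_{a\in B}G_i(x,a).$$
Both functions are available. For $x\in R$, the row $G_i(x,\cdot)$ has support $x_i/\mu$ and lists the values of $W$ on $x/\alpha_i$. Let $h_i(x)$ be this row up to a non-zero scalar.

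**Lemma V.4.** *The condition $\sigma_i(x)\ne0$ is a test on $R$ of width $|B|$, with morphism $h_i$.*

*Proof.* By Lemma III.2, the kernel of $h_i$ is a congruence with at most $|B|$ classes. Whether a row has sum zero depends only on its class. Finally, the support of $\sigma_i$ is a subuniverse. ∎

The values of $h_i$ are numbered using Lemma III.5, which only needs to compare values for equality.

Step 4 follows from the next statement.

**Theorem V.5.** *There is a congruence $\rho\le\kappa$ for which the following hold.*

1. *The pivots, the functions $G_i$ on $R$, and the function $W'$ are computable.*
2. *For $x\in R$, we have $W'(\pi(x))\ne0$ if and only if $\sigma_i(x)\ne0$ for every pivot $i$.*

Indeed, compose the tests of Lemma V.4 with the map $S\to R$, and append them to the presentation as a single list. The new relation maps onto the support of $W'$.

Each iteration adds boundedly many levels of subroutine calls and increases the lengths of numbers at most polynomially. So Theorem V.5 implies Theorem V.1. We prove it separately for the two types of $\mu$.

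### B. Non-abelian congruences

Suppose that $\mu$ is not abelian, and take $\rho=\kappa$. We show that the pivots contribute independently to the weight.

**Lemma V.6.** *Each $h_i$ is constant on every fibre.*

*Proof.* The map $h_i$ is constant on $\alpha_i$-classes by definition. By Lemma V.3, it suffices to show that it is also constant on $\alpha_j$-classes for every other pivot $j$. If this fails, minimality of $\alpha_j$ gives
$$\alpha_j\wedge\ker h_i=0.\tag{1}$$

Consider the available function
$$H((x,x'),a)=[\![x\mathrel{\alpha_j}x']\!]\,G_i(x,a)\,G_i(x',a)^{-1}.$$
If $x\mathrel{\alpha_j}x'$, then $x_i=x'_i$, and the row of $(x,x')$ has support $x_i/\mu$. By Lemma III.2, proportionality of rows is a congruence $\Delta$ on the algebra $\alpha_j$.

The row of $(x,x)$ is the indicator of $x_i/\mu$. Hence $(x,x)\mathrel\Delta(z,z)$ whenever $x\mathrel{\alpha_j}z$.

Conversely, suppose that $(x,x')$ is $\Delta$-related to a diagonal pair. Its row is then constant on its support, so $h_i(x)=h_i(x')$. By (1), $x=x'$. The diagonal is thus a union of $\Delta$-classes.

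By (A2), $\alpha_j$ is abelian. By (A3), so is its image $\mu$, a contradiction. ∎

Fix $x\in R$. By Lemma V.6, changing pivot $i$ from $x_i$ to $a$ multiplies $W$ by $G_i(x,a)/W(x)$, whatever values the other pivots have in the fibre. Summing over the product of Lemma V.3 gives
$$W'(\pi(x))=W(x)\prod_{i\in I}\frac{\sigma_i(x)}{W(x)}.\tag{2}$$
This proves part 2 of Theorem V.5.

For part 1, take $i\in V$ and search for $x\in R$ with $|x_i/\mu|>1$. By (A1), $i$ is a pivot exactly when some tuple in the fibre of $x$ first differs from $x$ at $i$. Boundedly many searches decide this.

Given the pivots, $G_i(x,a)$ requires one search and one evaluation of $W$. To compute $W'(y)$, search for $x\in R$ with $\pi(x)=y$. Return $0$ if there is none, and apply (2) otherwise.

### C. Abelian congruences

Suppose now that $\mu$ is abelian, of characteristic $p$. Each fibre $X$ is an affine space over $\mathbb F_p$. Write $L$ for its direction.

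Translations can be named by points only after an origin has been chosen, and choosing an origin in each fibre would not give an available function. We therefore keep the origin as an extra variable, as [12] keeps all base orderings. Define
$$H((x,x',z),z')=\frac{W(m(x,z,z'))}{W(m(x',z,z'))}$$
when $x,x',z,z'$ lie in one fibre, and $H=0$ otherwise. By (A2), the graph of $m$ on $\kappa$-related triples is a subalgebra, so $H$ is available. In terms of $v=z'-z\in L$, the row of $(x,x',z)$ is
$$v\longmapsto W(x+v)/W(x'+v).$$

**Lemma V.7.** *For $u,w\in L$, the number*
$$\beta(u,w)=\frac{W(x+u+w)\,W(x)}{W(x+u)\,W(x+w)}\tag{3}$$
*does not depend on $x\in X$.*

*Proof.* Fix $z\in X$. Write $(x,x')\approx(y,y')$ when the rows of $(x,x',z)$ and $(y,y',z)$ are proportional. By Lemma III.2 and idempotence, $m$ preserves this relation on $X^2$.

All diagonal pairs have the same constant row. Applying $m$ to the three instances
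$$(x,x')\approx(x,x'),\qquad(x,x)\approx(x,x),\qquad(x,x)\approx(x+u,x+u)$$
gives $(x,x')\approx(x+u,x'+u)$.

Take $x=x'+w$. The quotient of these two rows at $v$ is expression (3) at the point $x'+v$. Proportionality says that it does not depend on $v$. ∎

The function $\beta$ is symmetric, and it satisfies
$$\frac{W(x+w+u)}{W(x+w)}=\beta(u,w)\,\frac{W(x+u)}{W(x)}.\tag{4}$$
Applying (4) twice gives $\beta(u,w+w')=\beta(u,w)\beta(u,w')$. The values of $\beta$ are therefore $p$-th roots of unity, and their exponents define a symmetric bilinear form over $\mathbb F_p$.

Let $N=\{u\in L:\beta(u,\cdot)=1\}$ be its radical. By (4), the function
$$\chi(u)=W(x+u)/W(x)\qquad(u\in N)$$
does not depend on $x\in X$. It is consequently a character of $N$.

**Lemma V.8.** *The sum $\sum_{x\in X}W(x)$ is non-zero if and only if $\chi$ is trivial. Given an affine basis of $X$ and an oracle for $W$, a $\{p\}$-shallow algorithm computes this sum.*

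This statement about quadratic exponential sums is proved in Appendix B.

Let $\rho$ relate $x$ and $x'$ when they lie in one fibre and $x-x'$ belongs to the radical of that fibre. This is an equivalence relation. By (4), it holds exactly when the rows of $(x,x',x)$ and $(x,x,x)$ in $H$ are non-zero and proportional. By Lemma III.2, it is a subalgebra of $R^2$, and hence a congruence.

By Lemma V.3, the $\alpha_i$-classes in a fibre $X$ are cosets of subspaces $N_i$ with $N=\bigoplus_{i\in I}N_i$. Moreover,
$$\sigma_i(x)=W(x)\sum_{u\in N_i}\chi(u).$$
This is non-zero exactly when $\chi$ is trivial on $N_i$. Lemma V.8 now gives part 2 of Theorem V.5.

For part 1, let $x\in R$. For each $i\in V$ and $a\in x_i/\mu$, search for a point in the fibre of $x$ that agrees with $x$ before $i$ and has value $a$ at $i$. The differences between these points and $x$ span $L$, since subtracting them clears any vector of $L$ coordinate by coordinate.

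Evaluating (3) on a basis gives $\beta$, and then linear algebra gives $x/\rho=x+N$. The pivots and the functions $G_i$ are obtained as in Section V-B, with linear systems in $x+N$ replacing searches in the fibre. Finally, $W'(y)$ is $0$ if a search finds no point above $y$, and is given by Lemma V.8 otherwise.

This completes the proofs of Theorems V.5 and V.1. ∎

## VI. Conclusion

We have determined, up to shallow reductions, the complexity of every counting constraint satisfaction problem that is not $\#\mathsf P$-hard. Each one is equivalent to linear algebra over finitely many prime fields. Unless $\mathsf{NC}^2=\mathsf P$, none of them is $\mathsf P$-hard under logspace reductions. This applies in particular to unweighted counting and to graph partition functions with complex weights.

The cancellations along a congruence cannot in general be read off the original constraints. They are, however, described by morphisms with bounded images, and this lets us impose all of them at once.

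We do not settle the corresponding classification for decision problems, where tractability does not imply a Mal'tsev term. Our algorithm also uses the order of the input, both to select tests and to choose pivots. It would be interesting to know whether the same sums can be defined on unordered instances in Group Order Logic.

## Appendix A. Proof of Lemma II.2

Equality constraints are removed by merging connected sets of variables. A finite subset of $\langle\mathcal F\rangle$ is obtained by finitely many operations, so it suffices to add one function at a time. Products and sums are handled by local replacement, with fresh variables for each summation.

Consider an instance with $k$ occurrences of $\chi\circ F$. Let $c_1,\dots,c_M$ be the distinct products of $k$ non-zero values of $F$. Since $F$ is fixed, there are polynomially many of them. We list them in logarithmic space by enumerating exponent vectors, which also gives the numbers $\chi(c_l)$.

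Let $a_l$ be the total weight of the other constraints, summed over the assignments for which the product of $F$ on these $k$ scopes is $c_l$. The desired value is $\sum_la_l\chi(c_l)$.

Replacing every occurrence of $\chi\circ F$ by $j$ copies of $F$ gives an instance of value $Z_j=\sum_la_lc_l^{\,j}$. Query $Z_1,\dots,Z_M$ simultaneously, and expand the polynomials
$$\prod_{l'\ne l}\frac{t-c_{l'}}{c_l-c_{l'}}=\sum_{j=0}^{M-1}q_{l,j}\,t^j.$$
Then $a_l=c_l^{-1}\sum_jq_{l,j}Z_{j+1}$. All this arithmetic takes place in a fixed number field, and thus in logarithmic space. ∎

## Appendix B. Proof of Lemma V.8

Write $\Sigma=\sum_{x\in X}W(x)$. Translating by $u\in N$ gives $\Sigma=\chi(u)\Sigma$. So $\Sigma=0$ if $\chi$ is not trivial.

Suppose that $\chi$ is trivial. By (4), the sum $\sum_xW(x+u)/W(x)$ vanishes when $u\notin N$ and equals $|X|$ when $u\in N$. Hence
$$\Sigma\cdot\sum_{x\in X}W(x)^{-1}=\sum_{u\in L}\sum_{x\in X}\frac{W(x+u)}{W(x)}=|N|\,|X|\ne0.$$
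This proves the first assertion, and reduces the test $\Sigma=0$ to linear algebra. Assume from now on that $\Sigma\ne0$.

Let $e_1,\dots,e_d$ be a basis of $L$. Let $L_j$ be the span of $e_1,\dots,e_j$, and let $\mathrm{rad}_j$ be the radical of the restriction of $\beta$ to $L_j$. For $z\in X$, put
$$\Sigma_j(z)=\sum_{v\in L_j}W(z+v).$$
The argument above applies to $z+L_j$. It shows that $\Sigma_j(z)\ne0$ exactly when the character $u\mapsto W(z+u)/W(z)$ of $\mathrm{rad}_j$ is trivial.

By (4), this is a linear system in $z$, with one equation for each basis vector of $\mathrm{rad}_j$. The system is solvable, because $\Sigma$ is a sum of values of $\Sigma_j$. Compute a solution $z_j$ for each $j=0,\dots,d$, simultaneously.

We next compute the ratio $\Sigma_j(z)/\Sigma_j(z_j)$ for a given $z$. It is $0$ if $z$ violates the system. Otherwise, by (4), the character $\beta(\cdot,z_j-z)$ is trivial on $\mathrm{rad}_j$.

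The characters of $L_j$ that are trivial on $\mathrm{rad}_j$ are exactly the functions $\beta(\cdot,v)$ with $v\in L_j$. So linear algebra gives $v\in L_j$ such that $\beta(\cdot,z+v-z_j)$ is trivial on $L_j$. By (4), the functions $W(z+v+\cdot)$ and $W(z_j+\cdot)$ are proportional on $L_j$. Since $\Sigma_j(z)=\Sigma_j(z+v)$, we obtain
$$\frac{\Sigma_j(z)}{\Sigma_j(z_j)}=\frac{W(z+v)}{W(z_j)}.$$

Finally, $\Sigma_{j+1}(z)=\sum_{c\in\mathbb F_p}\Sigma_j(z+c\,e_{j+1})$. Telescoping gives
$$\Sigma=\Sigma_d(z_d)=W(z_0)\prod_{j=0}^{d-1}\ \sum_{c\in\mathbb F_p}\frac{\Sigma_j(z_{j+1}+c\,e_{j+1})}{\Sigma_j(z_j)}.$$
All the ratios are computed simultaneously, and the remaining arithmetic is in logarithmic space. ∎
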